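\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\limone}{\varprojlim\nolimits^1}

\begin{document}

\title[The K\"unneth formula implies the UCT]{The K\"unneth formula implies the UCT for nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

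\begin{abstract}
For arbitrary separable $C^*$-algebras $A$ and $B$, we identify the Hausdorffized $E$-theory group $EL(A,B)$, together with its topology, with the group of natural transformations $K_0(A\otimes_{\max}\,\cdot\,)\to K_0(B\otimes_{\max}\,\cdot\,)$. This is a universal multicoefficient theorem with no UCT hypothesis. We show that a separable nuclear $C^*$-algebra satisfies the UCT if and only if it satisfies the K\"unneth formula, and that this can be tested against one fixed coefficient algebra. We also show that every continuous homology theory on separable $C^*$-algebras with countable values is $K$-theory with coefficients. The proofs rest on an explicit Spanier--Whitehead dual, in the form of an inverse system, for every separable $C^*$-algebra.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS} computes $KK(A,B)$ from the $K$-theory of $A$ and $B$. It holds for a separable $C^*$-algebra $A$ exactly when $A$ is $KK$-equivalent to a commutative $C^*$-algebra. Its older companion is Schochet's K\"unneth formula \cite{Schochet}, the exact sequence
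\begin{equation}\label{eq:kunneth}\tag{K}
0\longrightarrow K_*(A)\otimes K_*(D)\longrightarrow K_*(A\otimes D)\longrightarrow \mathrm{Tor}\big(K_*(A),K_*(D)\big)\longrightarrow 0 .
\end{equation}
One says that $A$ \emph{satisfies the K\"unneth formula} if this holds for every separable $C^*$-algebra $D$. Throughout the paper, tensor products of $C^*$-algebras are maximal unless marked otherwise. For nuclear $A$ the choice is immaterial.

It is not known whether either property holds for all separable nuclear $C^*$-algebras; see Problems~II and~IV in the list of Schafhauser, Tikuisis, and White \cite{STW}. The UCT implies the K\"unneth formula, and the latter has been studied as an a priori weaker and more accessible substitute \cite{CEO, Willett, STW}. For non-nuclear algebras and the minimal tensor product it really is weaker. If $G$ is an infinite hyperbolic group with property~(T), then $C^*_r(G)$ fails the UCT \cite{Skandalis} but satisfies the minimal K\"unneth formula \cite{CEO, Lafforgue}. In this paper, we prove that for nuclear $C^*$-algebras the two properties are the same.

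\begin{maintheorem}\label{thm:kunneth}
There is a separable $C^*$-algebra $U$ with $K_*(U)=0$ such that the following are equivalent for every separable nuclear $C^*$-algebra $A$:
\begin{enumerate}
\item $A$ satisfies the UCT;
\item $A$ satisfies the K\"unneth formula;
\item $K_*(A\otimes U)=0$.
\end{enumerate}
For an arbitrary separable $C^*$-algebra $A$, each of {\rm(ii)} and {\rm(iii)} holds if and only if $A$ is $E$-equivalent to a commutative $C^*$-algebra.
\end{maintheorem}

This does not decide whether all nuclear $C^*$-algebras satisfy the UCT. It shows that the whole obstruction is the ordinary $K$-theory of a single tensor product.

Behind Theorem~\ref{thm:kunneth} is a description of $E$-theory in terms of $K$-theory that is valid for all separable $C^*$-algebras. Carri\'on and Schafhauser \cite{CS} defined a topology on the Connes--Higson group $E(A,B)$ and introduced the quotient $EL(A,B)=E(A,B)/\overline{\{0\}}$. For nuclear $A$, this is the group $KL(A,B)$ of \cite{Dadarlat}, which is used to classify $^*$-homomorphisms. When $A$ is $E$-equivalent to a commutative $C^*$-algebra, they identify $EL(A,B)$ with the group of homomorphisms of total $K$-theory \cite[Theorem~4.8]{CS}, by way of the universal multicoefficient theorem of Dadarlat and Loring \cite{DL}. We show that the hypothesis on $A$ can be dropped if all separable $C^*$-algebras are admitted as coefficients.

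Write $\bK(A)$ for the functor $D\mapsto K_0(A\otimes D)$ on separable $C^*$-algebras and $^*$-homomorphisms. Let $\Hom(\bK(A),\bK(B))$ be the group of natural transformations, with the topology of pointwise convergence, all $K$-groups being discrete.

\begin{maintheorem}\label{thm:umct}
For all separable $C^*$-algebras $A$ and $B$, the natural map
\[ EL(A,B)\longrightarrow \Hom\big(\bK(A),\bK(B)\big) \]
is an isomorphism of topological groups. Moreover, an element of $E(A,B)$ is invertible if and only if it induces an isomorphism $\bK(A)\to\bK(B)$.
\end{maintheorem}

In particular, $\bK$ classifies stable Kirchberg algebras, with or without the UCT (Corollary~\ref{cor:kirchberg}).

Both theorems come from a form of Spanier--Whitehead duality. A dual of $A$ in the usual sense gives an isomorphism $KK(A,B)\cong K_0(B\otimes Z)$ for a fixed algebra $Z$. Such duals exist for nuclear UCT algebras with finitely generated $K$-theory, and they can fail to exist without finite generation \cite{KS}. It turns out that every separable $C^*$-algebra has a dual inverse system.

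\begin{maintheorem}\label{thm:duality}
For every separable $C^*$-algebra $A$, there are an inverse system $Z_1\leftarrow Z_2\leftarrow\cdots$ of separable $C^*$-algebras and compatible classes $\eta_n\in K_0(A\otimes Z_n)$ with the following property. For every separable $C^*$-algebra $B$, there is an exact sequence
\[ 0\longrightarrow \limone K_1(B\otimes Z_n)\longrightarrow E(A,B)\longrightarrow \varprojlim K_0(B\otimes Z_n)\longrightarrow 0, \]
natural in $B$, in which the surjection is $f\mapsto (f_*\eta_n)_n$. This map induces an isomorphism of topological groups $EL(A,B)\cong\varprojlim K_0(B\otimes Z_n)$.
\end{maintheorem}

Exact sequences of this shape were obtained by Willett and Yu \cite{WY} from controlled $KK$-groups and by Carri\'on \cite{Carrion} from shape systems. The new feature is that the terms are $K$-groups of tensor products with algebras independent of $B$.

Call a functor from separable $C^*$-algebras to abelian groups a \emph{homology theory} if it is homotopy invariant, stable, and half-exact, and call it \emph{continuous} if it preserves sequential inductive limits. Bunke and D\"unzinger \cite{BD} proved that $E$-theory is compactly assembled. They deduced that $E$-equivalences are detected by the collection of all (spectrum-valued) continuous homology theories. Our last result, an analog of Adams' representability theorem \cite{Adams}, says what the continuous homology theories with countable values are.

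\begin{maintheorem}\label{thm:represent}
Every continuous homology theory with countable values is isomorphic to $\bK(D)$ for a separable $C^*$-algebra $D$, which is unique up to $E$-equivalence. Hence $\bK$ is an equivalence between the Hausdorffized $E$-theory category and the category of such homology theories.
\end{maintheorem}

We close with an outline of the method. Suppose that $A$ is unital, and let $x_0=1,x_1,x_2,\dots$ be self-adjoint elements spanning a dense subalgebra. Roughly, $Z_n$ is the universal $C^*$-algebra on self-adjoint elements $a_i$ of size at most $R_n$ such that $\sum x_i\otimes a_i$ has no spectrum in $(0,1)$, and $\eta_n$ is the class of the positive spectral projection. The task is to turn a $K$-theory class of $B\otimes Z_n$ into an approximate homomorphism. A class in $K_1(B\otimes Z_n)$ is represented by an invertible polynomial in the $a_i$. Since the tensor product is maximal, its invertibility is witnessed by a sum of squares. After linearization this witness becomes a single matrix inequality over $B$. Completing the square then produces a linear map $y$ into matrices over $B$ that satisfies finitely many of the Riccati equations
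\[ y(b)^*y(b')=y(b^*b')+y(b'^*b)^* \]
up to an error of order $1/R_n$. Exact solutions with $1-y(1)$ invertible are the same as representations of the suspension of $A$.

Some of the ingredients are borrowed from elsewhere. The linearization is the one in the proof of Bott periodicity by Atiyah and Bott \cite{AB}. The sums of squares come from the Positivstellensatz of Helton and McCullough \cite{HM}. The matrix inequality is modeled on the $(D,G)$-scalings of robust control theory \cite{FTD}.

\section{$E$-theory and sums of squares}\label{sec:prelim}

In this section we fix notation and state the known results that will be used. We write $\odot$ for the algebraic tensor product and $A^+$ for the algebra obtained by adjoining a new unit to $A$. The suspension is $SA=C_0(\mathbb T\setminus\{1\})\otimes A$, and $z$ denotes the coordinate function on $\mathbb T$.

\subsection{$E$-theory and its topology}\label{sec:prelim-E}

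References for the next two paragraphs are \cite{CH, Higson, GHT, BD} and \cite[Section~25]{Blackadar}. The separable $C^*$-algebras, with morphism groups $E(A,B)$, form a triangulated category in which $c_0$-direct sums are countable coproducts. Tensoring with a separable $C^*$-algebra is an exact functor on this category. We have $E(\C,B)=K_0(B)$, and $E(A,B)=KK(A,B)$ when $A$ is nuclear. For an inductive system $(A_n)$, there is a natural Milnor sequence
\begin{equation}\label{eq:milnor}
0\longrightarrow\limone E(A_n,SB)\longrightarrow E\big(\varinjlim A_n,B\big)\longrightarrow\varprojlim E(A_n,B)\longrightarrow0 .
\end{equation}

Every homology theory extends uniquely to an additive functor on the $E$-theory category, and this extension takes exact triangles to long exact sequences. Examples are $E(A,\,\cdot\,)$ and $K_j(\,\cdot\,\otimes D)$. We write $f_*$ for the map induced by $f\in E(A,B)$. Every morphism in $E$-theory is a composite of classes of $^*$-homomorphisms and inverses of such classes. Therefore, a transformation between homology theories that is natural for $^*$-homomorphisms is natural for all morphisms in $E$-theory.

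The facts we need about the topology are Theorems~A, 3.10, and~4.5 of \cite{CS}. Here $\mathbb N^\dag=\mathbb N\cup\{\infty\}$.

\begin{theorem}[Carri\'on--Schafhauser]\label{thm:CS}
For separable $A$ and $B$, the group $E(A,B)$ is a second countable topological group, and the composition product is continuous. Further, the following hold.
\begin{enumerate}
\item We have $f_n\to f_\infty$ in $E(A,B)$ if and only if some element of $E(A,C(\mathbb N^\dag,B))$ evaluates to $f_n$ at each $n\in\mathbb N^\dag$.
\item For an inductive system $(A_n)$ of separable $C^*$-algebras, the natural map $EL(\varinjlim A_n,B)\to\varprojlim EL(A_n,B)$ is an isomorphism of topological groups.
\end{enumerate}
\end{theorem}

By (i), the suspension isomorphism $E(A,B)\to E(SA,SB)$ is a homeomorphism. Part (i) also shows that the map in Theorem~\ref{thm:umct} is well defined and continuous, as follows.

\begin{lemma}\label{lem:continuous}
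Let $A$, $B$, and $D$ be separable and let $\kappa\in K_j(A\otimes D)$. The map $E(A,B)\to K_j(B\otimes D)$ given by $f\mapsto f_*\kappa$ is continuous for the discrete topology on the target. In particular, it factors through $EL(A,B)$.
\end{lemma}

\begin{proof}
If $f_n\to f_\infty$, then the classes $(f_n)_*\kappa$ are the evaluations of one element of $K_j(C(\mathbb N^\dag,B\otimes D))$. By the continuity of $K$-theory, they are eventually equal to $(f_\infty)_*\kappa$.
\end{proof}

Every separable $C^*$-algebra $A$ is $E$-equivalent to a non-zero unital one. Indeed, a unital $^*$-homomorphism $\mathcal O_2\to M(A\otimes\mathcal K)$ gives a unital split extension of $\mathcal O_2$ by $A\otimes\mathcal K$, and $\mathcal O_2$ is $KK$-equivalent to $0$.

\subsection{Quadratic modules}

A \emph{quadratic module} in a unital complex $^*$-algebra $\mathcal B$ is a set $\mathcal M$ of self-adjoint elements that contains $1$ and is closed under addition and under the maps $b\mapsto h^*bh$ for $h\in\mathcal B$. It is \emph{archimedean} if for each $b\in\mathcal B$ there is $t>0$ with $t-b^*b\in\mathcal M$. The elements $b$ with this property form a $^*$-subalgebra, so it is enough to check it on generators. We use the following standard form of the Positivstellensatz; see \cite{HM, Ozawa}.

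\begin{lemma}\label{lem:psatz}
Let $\mathcal M\subseteq\mathcal B$ be an archimedean quadratic module, let $b=b^*\in\mathcal B$, and let $\epsilon>0$. Suppose $\pi(b)\geq\epsilon$ for every cyclic unital $^*$-representation $\pi$ of $\mathcal B$ by bounded operators such that $\pi(\mathcal M)\geq0$. Then $b\in\mathcal M$.
\end{lemma}

\begin{proof}
The unit is an algebraic interior point of the convex cone $\mathcal M$ in the self-adjoint part of $\mathcal B$. If $b\notin\mathcal M$, the Hahn--Banach theorem gives a functional $\varphi$ with $\varphi(1)=1$, $\varphi(\mathcal M)\geq0$, and $\varphi(b)\leq0$. Its GNS representation contradicts the hypothesis.
\end{proof}

We will also use the following observation more than once. If $(v_t)$ is a path of left invertible elements of a unital $C^*$-algebra and one $v_t$ is invertible, then all of them are. This holds because $v_t(v_t^*v_t)^{-1}v_t^*$ is a path of projections.

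\section{Pencils and Riccati equations}\label{sec:riccati}

This section contains the main argument. To a finite system of quadratic equations we attach a $C^*$-algebra $Z$, and we show that $K_1(B\otimes Z)$ classifies approximate solutions of the system in matrices over $B$. The precise statement is Theorem~\ref{thm:riccati}, which is proved in Sections~\ref{sec:certificates} and~\ref{sec:gains}.

\subsection{Quadratic systems}

We start with the algebra $Z$.

\begin{definition}\label{def:Z}
A \emph{quadratic system} $c$ consists of non-empty finite sets $I\subseteq J$ and self-adjoint matrices $c^k=(c^k_{ij})\in M_I(\C)$ for $k\in J$. For $R>0$, let $Z(c,R)$ be the universal $C^*$-algebra generated by self-adjoint elements $a_k$, $k\in J$, subject to
\[ \Big\|\sum_{k\in J}a_k^2\Big\|\leq R^2\quad\text{and}\quad (T_{ij})_{i,j\in I}\geq0,\qquad\text{where } T_{ij}=a_ia_j-\sum_{k\in J}c^k_{ij}a_k . \]
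\end{definition}

No unit is included among the generators. For $R'\leq R$, there is a canonical surjection $Z(c,R)\to Z(c,R')$. In the rest of this section, $c$ is fixed, $Z(R)=Z(c,R)$, and $B$ is a unital $C^*$-algebra.

A \emph{row} over $B$ is a family $X=(X_k)_{k\in J}$ of $r\times s$ matrices over $B$, regarded as a single $r\times s|J|$ matrix. Thus, for two rows, $X^*X'$ is the block matrix $(X_k^*X'_l)_{k,l\in J}$. We call $X$ \emph{square} if $r=s$, and \emph{supported on $I$} if $X_k=0$ for $k\notin I$. For a square matrix $\Delta$, let $\hat\Delta$ be the $J\times J$ block diagonal matrix with all diagonal blocks equal to $\Delta$. Put
\[ X(a)=\sum_{k\in J}X_k\otimes a_k\qquad\text{and}\qquad q_k(X)=\sum_{i,j\in I}c^k_{ij}X_i^*X_j . \]
If $X$ is supported on $I$, then in $M_s(B\otimes Z(R))$ we have
\begin{equation}\label{eq:basic}
X(a)^*X(a)-\sum_{k\in J}q_k(X)\otimes a_k=\sum_{i,j\in I}X_i^*X_j\otimes T_{ij}\geq0 .
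\end{equation}

Let $\C\langle a\rangle$ be the free unital $^*$-algebra on self-adjoint variables $a_k$, $k\in J$. A \emph{monic polynomial} over $B$ is an element $\Lambda\in M_m(B)\odot\C\langle a\rangle$ with constant term $1$. It is \emph{(left) invertible over $Z(R)$} if its image in $M_m(B\otimes Z(R)^+)$ is so. If $\Lambda$ is invertible over $Z(R)$, it has a class
\[ [\Lambda]\in K_1(B\otimes Z(R))\subseteq K_1(B\otimes Z(R)^+). \]
By density, every element of $K_1(B\otimes Z(R))$ has this form. The \emph{pencil} of a square row $Y$ is the monic polynomial $\Lambda_Y=1-Y(a)$.

\begin{definition}
An \emph{$\epsilon$-solution} of $c$ over $B$ is a square row $y$, supported on $I$, such that the self-adjoint matrices
\[ \rho_k(y)=y_k+y_k^*-q_k(y),\qquad k\in J, \]
have norm at most $\epsilon$. Two $\epsilon$-solutions $y$ and $y'$ are \emph{$\epsilon$-equivalent} if $y\oplus0$ and $y'\oplus0$ are joined by a norm-continuous path of $\epsilon$-solutions, for zero blocks of suitable sizes.
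\end{definition}

Conjugating by a path of scalar unitaries shows that $0\oplus y$ is $\epsilon$-equivalent to $y$.

\begin{theorem}\label{thm:riccati}
Let $R>0$.
\begin{enumerate}
\item For every $\zeta\in K_1(B\otimes Z(R))$, there is a $2/R$-solution $y$ over $B$ such that $\Lambda_y$ is invertible over $Z(R/3)$ and $[\Lambda_y]$ is the image of $\zeta$ in $K_1(B\otimes Z(R/3))$.
\item Let $y$ and $y'$ be $1/(2|J|R)$-solutions over $B$ whose pencils are invertible over $Z(R)$. If $[\Lambda_y]=[\Lambda_{y'}]$ in $K_1(B\otimes Z(R))$, then $y$ and $y'$ are $2/R$-equivalent.
\end{enumerate}
\end{theorem}

The error $2/R$ does not depend on the degree of a polynomial representing $\zeta$, nor on the norm of its inverse. This uniformity is essential in Section~\ref{sec:dual}.

\subsection{Certificates}\label{sec:certificates}

The first step is to express the invertibility of a pencil by an inequality that involves only $B$.

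\begin{definition}
Let $Y$ be a square row of $s\times s$ matrices over $B$. A \emph{certificate of radius $R$} for $Y$ is a triple $(X,G,\Delta)$ consisting of a row $X$ of $r\times s$ matrices over $B$ supported on $I$, a row $G$ of $s\times s$ matrices over $B$, and a positive invertible $\Delta\in M_s(B)$, such that
\begin{gather}
G_k+G_k^*=q_k(X)\quad\text{for all }k\in J,\label{eq:cert1}\\
X^*X+R^2\,Y^*\Delta Y\leq\hat\Delta+Y^*G+G^*Y.\label{eq:cert2}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:left-invertible}
If $Y$ has a certificate of radius $R$ and $R'<R$, then $\Lambda_Y$ is left invertible over $Z(R')$.
\end{lemma}

\begin{proof}
If not, some state vanishes on $\Lambda_Y^*\Lambda_Y$. Then there are a unital representation of $B\otimes Z(R')^+$ on a Hilbert space $\mathcal H$ and a non-zero $\xi\in\mathcal H^s$ with $Y(a)\xi=\xi$. The row $Y$ maps the column $(a_k\xi)_{k\in J}$ to $\xi$. Evaluating \eqref{eq:cert2} on this column, and then using \eqref{eq:cert1} and \eqref{eq:basic}, we get
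\begin{align*}
\|X(a)\xi\|^2+R^2\langle\Delta\xi,\xi\rangle
&\leq\sum_k\langle\Delta a_k\xi,a_k\xi\rangle+\sum_k\big\langle(G_k+G_k^*)a_k\xi,\xi\big\rangle\\
&\leq (R')^2\langle\Delta\xi,\xi\rangle+\|X(a)\xi\|^2 .
\end{align*}
This is impossible, since $\langle\Delta\xi,\xi\rangle>0$.
\end{proof}

For a converse, we first linearize. Let $\Lambda\in M_m(B)\odot\C\langle a\rangle$ be monic of degree at most $d+1$. Let $W_d$ be the set of words in the $a_k$ of length at most $d$, including the empty word, and put $s=m|W_d|$. We view $s\times s$ matrices as $W_d\times W_d$ matrices of $m\times m$ blocks. Let $\omega$ be the block column $(1_m\otimes w)_{w\in W_d}$. There are unique $m\times s$ matrices $\lambda_k$ over $B$ with
\[ \Lambda=1-\sum_{k\in J}\lambda_k\,a_k\,\omega . \]
Let $e$ be the scalar $m\times s$ matrix that selects the block of the empty word. Let $V_k$ be the scalar $s\times s$ matrix that sends the block $w$ identically to the block $a_kw$ when $|w|<d$, and to zero when $|w|=d$. The \emph{companion row of depth $d$} of $\Lambda$ is given by
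\[ Y_k=e^*\lambda_k+V_k . \]

\begin{lemma}\label{lem:companion}
If $\Lambda$ is invertible over $Z(R)$ and $Y$ is a companion row of $\Lambda$, then $\Lambda_Y$ is invertible over $Z(R)$ and $[\Lambda_Y]=[\Lambda]$.
\end{lemma}

\begin{proof}
The matrix $V(a)$ is nilpotent, and $(1-V(a))^{-1}e^*=\omega$. We have
\[ \Lambda_Y=\big(1-e^*\lambda(a)(1-V(a))^{-1}\big)\big(1-V(a)\big). \]
The first factor is block triangular with diagonal blocks $\Lambda$ and $1$. The second is joined to $1$ through the invertible elements $1-tV(a)$.
\end{proof}

The next proposition is the place where the maximal tensor product is essential.

\begin{proposition}\label{prop:certificate}
If a monic polynomial $\Lambda$ is invertible over $Z(R)$, then for all sufficiently large $d$, its companion row of depth $d$ has a certificate of radius $R$.
\end{proposition}

\begin{proof}
Put $t=R^2-\sum_ka_k^2$. Let $\mathcal M$ be the set of finite sums of elements of the forms
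\[ h^*h,\qquad g^*tg,\qquad\sum_{i,j\in I}f_i^*T_{ij}f_j \]
in $M_m(B)\odot\C\langle a\rangle$. This is a quadratic module. It is archimedean, as it contains $R^2-a_k^2$ for all $k$ and $\|b\|^2-b^*b$ for all $b\in M_m(B)$. In a cyclic representation that is positive on $\mathcal M$, the $a_k$ satisfy the relations of Definition~\ref{def:Z} and commute with $M_m(B)$. Such a representation therefore factors through $M_m(B)\otimes Z(R)^+$. By Lemma~\ref{lem:psatz}, there is $\epsilon>0$ with $\Lambda^*\Lambda-\epsilon\in\mathcal M$.

Fix an expression for this element as a sum of the above forms, and let $d$ be at least the degree of $\Lambda$ and of each $f_i$, $g$, and $h$ that occurs. Add to it $\epsilon$ times the telescoping identity
\[ 1=\sum_{w\in W_d}R^{-2|w|-2}\,w^*tw+R^{-2d-2}\sum_{|w|=d+1}w^*w . \]
Let $\tilde\omega$ be the block column $(1_m\otimes w)_{w\in W_{d+1}}$. Collecting coefficients, we obtain
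\begin{equation}\label{eq:sos}
\Lambda^*\Lambda=\sum_{i,j\in I}\omega^*X_i^*\,T_{ij}\,X_j\omega+\omega^*\Delta\,t\,\omega+\tilde\omega^*H\tilde\omega ,
\end{equation}
where the $X_i$ are $r\times s$ matrices over $B$ for some $r$, and $\Delta$ and $H$ are positive matrices over $B$. The contribution of the telescoping identity makes $\Delta$ invertible. Put $X_k=0$ for $k\notin I$.

Let $\Xi$ and $N_k$ be the scalar matrices with $\Xi\tilde\omega=\omega$ and $N_k\tilde\omega=a_k\omega$, and let $N$ be the block column $(N_k)_{k\in J}$. Let $\ell$ be the matrix over $B$ with $\ell\tilde\omega=\Lambda$. Then \eqref{eq:sos} says that $\tilde\omega^*Q\tilde\omega=0$ for the self-adjoint matrix
\[ Q=N^*(X^*X-\hat\Delta)N+R^2\,\Xi^*\Delta\Xi-\tfrac12\sum_k\big(\Xi^*q_k(X)N_k+N_k^*q_k(X)\Xi\big)+H-\ell^*\ell . \]
In other words, for each word $v$, the blocks of $Q$ at the positions $(w,w')$ with $w^*w'=v$ sum to zero. These positions are obtained by cutting $v$ at consecutive places, and two neighboring positions have the form $(w,a_kw')$ and $(a_kw,w')$ with $w,w'\in W_d$. Taking partial sums, we see that $Q$ is a sum of matrices with a block $b$ at $(w,a_kw')$, the block $-b$ at $(a_kw,w')$, and zeros elsewhere. Hence
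\[ Q=\sum_k\big(\Xi^*\Omega_kN_k-N_k^*\Omega_k\Xi\big) \]
for some $\Omega_k\in M_s(B)$. As $Q=Q^*$, we may replace $\Omega_k$ by $\frac12(\Omega_k-\Omega_k^*)$ and assume $\Omega_k^*=-\Omega_k$. Then $G_k=\frac12q_k(X)+\Omega_k$ satisfies \eqref{eq:cert1}, and comparing the two formulas for $Q$ gives
\begin{equation}\label{eq:gram}
N^*(X^*X-\hat\Delta)N+R^2\,\Xi^*\Delta\Xi-\Xi^*GN-N^*G^*\Xi=\ell^*\ell-H\leq\ell^*\ell .
\end{equation}

Each non-empty word in $W_{d+1}$ is $a_kw$ for a unique $k\in J$ and $w\in W_d$. So $N$ selects the blocks of the non-empty words, while the block of $\ell$ at the empty word is $1$. There is thus a unique matrix $M$ over $B$ with $NM=1$ and $\ell M=0$. Its block row at the empty word is $(\lambda_k)_{k\in J}$, and so $\Xi M$ is the companion row $Y$. Multiplying \eqref{eq:gram} by $M^*$ on the left and $M$ on the right gives \eqref{eq:cert2}.
\end{proof}

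\subsection{From certificates to solutions}\label{sec:gains}

A certificate forces $X$ to factor approximately through $G$, and such a factorization yields an approximate solution.

\begin{definition}
A \emph{gain} for a certificate $(X,G,\Delta)$ of radius $R$ is an $r\times s$ matrix $\Theta$ over $B$ such that
\[ \Theta\Delta\Theta^*\leq R^{-2}\quad\text{and}\quad F^*F\leq\hat\Delta,\qquad\text{where }F=X-\Theta G . \]
Its \emph{output} is the square row $y$ given by $y_k=X_k\Theta^*$.
\end{definition}

\begin{lemma}\label{lem:gain}
Every certificate of radius $R$ has a gain, and the output of every gain is a $2/R$-solution. Moreover, for a fixed row $Y$, the outputs of all gains of all certificates of radius $R$ for $Y$ are $2/R$-equivalent.
\end{lemma}

\begin{proof}
Put $\Sigma=\hat\Delta+R^{-2}G^*\Delta^{-1}G$. Completing the square shows that
\[ Y^*G+G^*Y-R^2Y^*\Delta Y\leq R^{-2}G^*\Delta^{-1}G, \]
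so \eqref{eq:cert2} gives $X^*X\leq\Sigma$. Define
\begin{equation}\label{eq:gain}
\Theta=R^{-2}X\Sigma^{-1}G^*\Delta^{-1}.
\end{equation}
Then $F=X\Sigma^{-1}\hat\Delta$. The matrices
\[ X\Sigma^{-1/2},\qquad R^{-1}\Sigma^{-1/2}G^*\Delta^{-1/2},\qquad\Sigma^{-1/2}\hat\Delta^{1/2} \]
are contractions. Hence $R\Theta\Delta^{1/2}$ and $F\hat\Delta^{-1/2}$ are contractions, and $\Theta$ is a gain.

For any gain, the output $y$ is supported on $I$, and $y_k=F_k\Theta^*+\Theta G_k\Theta^*$ for all $k\in J$. Also $q_k(y)=\Theta q_k(X)\Theta^*$, so \eqref{eq:cert1} gives
\[ \rho_k(y)=F_k\Theta^*+\Theta F_k^* . \]
As $\|F_k\Theta^*\|\leq\|F_k\Delta^{-1/2}\|\,\|\Delta^{1/2}\Theta^*\|\leq1/R$, the output is a $2/R$-solution.

The gains of a fixed certificate form a convex set, so their outputs are $2/R$-equivalent. If $(X,G,\Delta)$ and $(X',G',\Delta')$ are certificates of radius $R$ for $Y$, then so is
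\[ \left(\begin{pmatrix}\sqrt{1-t}\,X\\ \sqrt t\,X'\end{pmatrix},\ (1-t)G+tG',\ (1-t)\Delta+t\Delta'\right) \]
for each $t\in[0,1]$. The gain \eqref{eq:gain} of this certificate is continuous in $t$. Its outputs form a path from $y\oplus0$ to $0\oplus y'$, where $y$ and $y'$ are outputs for the two given certificates.
\end{proof}

Both parts of Theorem~\ref{thm:riccati} use the elementary inequality
\begin{equation}\label{eq:elementary}
X^*(X-F)+(X-F)^*X\geq\tfrac32X^*X-2F^*F ,
\end{equation}
which is a rearrangement of $(X-2F)^*(X-2F)\geq0$.

\begin{proof}[Proof of Theorem~\ref{thm:riccati}]
(i) By Lemma~\ref{lem:companion} and Proposition~\ref{prop:certificate}, we have $\zeta=[\Lambda_Y]$ for a row $Y$ that has a certificate $(X,G,\Delta)$ of radius $R$. Let $\Theta$ be a gain with output $y$, and put $Y'=\Theta^*X$.

We claim that $(X,G,2\Delta)$ is a certificate of radius $R/2$ for both $Y$ and $Y'$. This is clear for $Y$. For $Y'$, note that $R^2Y'^*\Delta Y'\leq X^*X$ and $Y'^*G=X^*(X-F)$. Using \eqref{eq:elementary} and $F^*F\leq\hat\Delta$, we obtain
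\[ X^*X+\tfrac12R^2\,Y'^*\Delta Y'\leq\tfrac32X^*X\leq2\hat\Delta+Y'^*G+G^*Y', \]
which proves the claim.

For a fixed triple, the rows satisfying \eqref{eq:cert2} form a convex set. By Lemma~\ref{lem:left-invertible}, the pencils of the rows $(1-t)Y+tY'$ are therefore left invertible over $Z(R/3)$. The one at $t=0$ is invertible, so all of them are, and $[\Lambda_{Y'}]$ is the image of $\zeta$. Finally, $\Lambda_{Y'}=1-\Theta^*X(a)$ and $\Lambda_y=1-X(a)\Theta^*$ are the two Schur complements of
\[ \begin{pmatrix}1&\Theta^*\\X(a)&1\end{pmatrix}. \]
Hence $\Lambda_y$ is invertible over $Z(R/3)$ and $[\Lambda_y]=[\Lambda_{Y'}]$.

(ii) After adding zero blocks, we may assume that $\Lambda_y$ and $\Lambda_{y'}$ are joined by a path of invertible elements of $1+M_m(B\otimes Z(R))$. Approximate it by a piecewise linear path of monic polynomials with endpoints $\Lambda_y$ and $\Lambda_{y'}$. The result is a monic polynomial over $C([0,1],B)$ that is invertible over $Z(R)$. Apply Proposition~\ref{prop:certificate} and Lemma~\ref{lem:gain} over $C([0,1],B)$. For some $d$, we obtain a path of $2/R$-solutions whose endpoints are outputs for certificates of radius $R$ for the companion rows of depth $d$ of $\Lambda_y$ and $\Lambda_{y'}$. By symmetry and the last part of Lemma~\ref{lem:gain}, it remains to show that $y$ is itself an output for a certificate of radius $R$ for the companion row $Y$ of $\Lambda_y$.

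This row is $Y_k=e^*y_ke+V_k$. Define
\[ X_k=y_ke,\qquad F_k=\tfrac12\rho_k(y)e,\qquad G=e^*(X-F), \]
and let $\Delta$ be the diagonal matrix whose block at $w\in W_d$ is the scalar $(2R^2)^{-|w|-1}$. Then $G_k+G_k^*=e^*q_k(y)e=q_k(X)$, which is \eqref{eq:cert1}. The matrices $e^*$ and $V_k$ have their ranges in disjoint sets of blocks, and $V_k$ increases word length by one. Hence
\[ R^2\,Y^*\Delta Y\leq\tfrac12X^*X+\tfrac12\hat\Delta . \]
The row $(\frac12\rho_k(y))_k$ has norm at most $1/(4R)$, and $e^*e\leq2R^2\Delta$, so $F^*F\leq\frac18\hat\Delta$. Since $eY=X$, we have $Y^*G=X^*(X-F)$. Now \eqref{eq:elementary} gives
\[ \hat\Delta+Y^*G+G^*Y\geq\tfrac32X^*X+\tfrac34\hat\Delta\geq X^*X+R^2\,Y^*\Delta Y . \]
So $(X,G,\Delta)$ is a certificate of radius $R$. As $X-eG=F$ and $e\Delta e^*=(2R^2)^{-1}$, the matrix $e$ is a gain. Its output is $X_ke^*=y_k$.
\end{proof}

\section{The dual system of a $C^*$-algebra}\label{sec:dual}

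Until the proof of Theorem~\ref{thm:duality}, and again in Section~\ref{sec:universal}, $A$ denotes a non-zero separable unital $C^*$-algebra. In Section~\ref{sec:presentation}, we present $SA$ by quadratic systems. In Section~\ref{sec:intertwine}, we apply Theorem~\ref{thm:riccati} to these systems and prove Theorem~\ref{thm:duality}. Section~\ref{sec:universal} shows that the classes $\eta_n$ generate $\bK(A)$.

\subsection{A presentation of the suspension}\label{sec:presentation}

We first choose generators for $A$ whose algebraic relations determine the norm.

\begin{lemma}\label{lem:generators}
There are self-adjoint elements $x_0=1,x_1,x_2,\dots$ of $A$ such that
\begin{enumerate}
\item $x_{2l-1}^2+x_{2l}^2=1$ for all $l\geq1$,
\item their linear span $\mathcal A$ is a dense $^*$-subalgebra of $A$, and
\item every unital $^*$-representation of $\mathcal A$ by bounded operators extends to $A$.
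\end{enumerate}
\end{lemma}

\begin{proof}
Choose a countable dense unital $^*$-subalgebra $\mathcal A_0\subseteq A$ over $\mathbb Q[i]$ that contains $(1-b^2)^{1/2}$ for each self-adjoint contraction $b\in\mathcal A_0$. Let $x_1,x_3,\dots$ enumerate these contractions, and put $x_{2l}=(1-x_{2l-1}^2)^{1/2}$. Then (i) and (ii) hold. If $\pi$ is a unital $^*$-representation of $\mathcal A$, then (i) and rational scaling give $\|\pi(b)\|\leq\|b\|$ for self-adjoint $b\in\mathcal A_0$. Both sides are continuous on the real span of finitely many $x_i$, so the inequality holds for all self-adjoint $b\in\mathcal A$. The $C^*$-identity now gives (iii).
\end{proof}

Put $I_n=\{0,\dots,2n\}$ and regard $M_{I_n}(\C)$ as a corner of $M_{I_{n+1}}(\C)$. Define a $^*$-preserving linear map
\[ \mu\colon\bigcup_nM_{I_n}(\C)\longrightarrow\mathcal A,\qquad\mu(e_{ij})=x_ix_j . \]
For $k\geq0$, put $c^k=\frac12(e_{0k}+e_{k0})$, so that $\mu(c^k)=x_k$. Next, choose increasing finite sets $I_n'$ of new indices, together with self-adjoint matrices $c^k$, such that $(c^k)_{k\in I'_n}$ is a basis of $M_{I_n}(\C)\cap\ker\mu$. Put $J_n=I_n\sqcup I_n'$, and let $c_n$ be the quadratic system $(c^k)_{k\in J_n}$. Fix real numbers $R_n$ with
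\begin{equation}\label{eq:radii}
R_1\geq3\qquad\text{and}\qquad R_{n+1}\geq4|J_n|R_n .
\end{equation}

\begin{definition}
Put $Z_n=Z(c_n,R_n)$. Let $P_n$ be the universal $C^*$-algebra generated by elements $y_i$, $i\in I_n$, subject to
\[ \|\rho_k(y)\|\leq2/R_n\quad(k\in J_n)\qquad\text{and}\qquad\|y_0+y_0^*-y_0y_0^*\|\leq2/R_n , \]
where $y_k=0$ for $k\in I_n'$.
\end{definition}

To see that $P_n$ exists, put $u=1-y_0$. Then $\rho_0(y)=1-u^*u$, which bounds $y_0$. By Lemma~\ref{lem:generators}(i), the element $y_{2l-1}^*y_{2l-1}+y_{2l}^*y_{2l}-y_0^*y_0$ is a fixed linear combination of the $\rho_k(y)$ with $k\in I_n'$, which bounds the other generators. Since $2/R_n<1$, the relation for $k=0$ makes $u$ left invertible, and in its presence the last relation says that $u$ is invertible. Thus, for unital $B$, a $^*$-homomorphism $P_n\to M_r(B)$ is the same as a $2/R_n$-solution of $c_n$ of size $r$ with $1-y_0$ invertible.

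There are $^*$-homomorphisms
\[ \alpha_n\colon P_n\to P_{n+1}\qquad\text{and}\qquad\gamma_n\colon Z_{n+1}\to Z_n . \]
The first is given by $y_i\mapsto y_i$. The second sends $a_k$ to $a_k$ for $k\in J_n$ and to $0$ otherwise. It is well defined because it takes the matrix $(T_{ij})$ of $c_{n+1}$ to the direct sum of the matrix $(T_{ij})$ of $c_n$ and a zero matrix. By \eqref{eq:radii}, $\gamma_n$ factors through $Z(c_{n+1},R_{n+1}/3)$.

\begin{proposition}\label{prop:presentation}
The assignment $y_i\mapsto(1-z)\otimes x_i$ defines an isomorphism $\varinjlim P_n\to SA$.
\end{proposition}

\begin{proof}
Since $(1-z)+(1-\bar z)=|1-z|^2$, the elements $(1-z)\otimes x_i$ satisfy all the relations with no error. They generate $SA$, so we obtain a surjective $^*$-homomorphism.

Represent $\varinjlim P_n$ faithfully on a Hilbert space $\mathcal H$. To prove injectivity, it is enough to find a representation of $SA$ on $\mathcal H$ with $(1-z)\otimes x_i\mapsto y_i$. In the limit, $u=1-y_0$ is unitary and $\rho_k(y)=0$ for all $k$. The relations indexed by $\bigcup_nI'_n$ say that there is a linear map $\sigma\colon\mathcal A\to\mathcal B(\mathcal H)$ with $\sigma(x_ix_j)=y_i^*y_j$. The others say that $\sigma(x_k)=y_k+y_k^*$. If $b=\sum t_ix_i$, then $(\sum t_iy_i)^*(\sum t_iy_i)=\sigma(b^*b)$. Hence $y(x_i)=y_i$ defines a linear map on $\mathcal A$, and
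\[ y(b)^*y(b')=\sigma(b^*b')\qquad\text{for all }b,b'\in\mathcal A . \]

As in Stinespring's construction, the formula $\pi(b)y(b')\xi=y(bb')\xi$ now defines a unital $^*$-representation of $\mathcal A$ on the closed span of $y(\mathcal A)\mathcal H$. Indeed, each $\pi(x_i)$ is well defined and contractive by Lemma~\ref{lem:generators}(i). Extend $\pi$ to $A$ by Lemma~\ref{lem:generators}(iii), and let it act by zero on the orthogonal complement. Then $\pi(x_k)y_0=y_k$, and
\[ u^*\pi(x_k)u=\pi(x_k)-y_k-y_k^*+\sigma(x_k)=\pi(x_k). \]
So $u$ commutes with $\pi(A)$, and $f\otimes b\mapsto f(u)\pi(b)$ is the required representation.
\end{proof}

\subsection{The duality}\label{sec:intertwine}

Put $L_n=\sum_{i\in I_n}x_i\otimes a_i\in A\otimes Z_n$. By the choice of the matrices $c^k$,
\[ L_n^2-L_n=\sum_{i,j\in I_n}x_ix_j\otimes T_{ij}\geq0 . \]
So the spectrum of $L_n$ misses $(0,1)$, and we may define
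\[ p_n=\chi_{[1,\infty)}(L_n)\in A\otimes Z_n\qquad\text{and}\qquad\eta_n=[p_n]\in K_0(A\otimes Z_n). \]
Note that $(\id\otimes\gamma_n)(p_{n+1})=p_n$.

For real $\lambda$, the function $1-(1-z)\lambda$ has a zero on $\mathbb T$ only if $\lambda=\frac12$. Hence $1-(1-z)\otimes L_n$ is invertible, and moving $L_n$ linearly to $p_n$ deforms it to the loop $zp_n+1-p_n$. Its class in $K_1(SA\otimes Z_n)$ is therefore the image of $\eta_n$ under the Bott map.

By Proposition~\ref{prop:presentation}, we have $SA\otimes Z_n=\varinjlim_mP_m\otimes Z_n$. So $1-\sum_{i\in I_n}y_i\otimes a_i$ is invertible in $(P_m\otimes Z_n)^+$ for all large $m$. We pass to a subsequence of the indices and relabel, so that this holds for $m=n+1$. This preserves \eqref{eq:radii}. Let
\[ \theta_n=\Big[1-\sum_{i\in I_n}y_i\otimes a_i\Big]\in K_1(P_{n+1}\otimes Z_n). \]
Then $(\id\otimes\gamma_n)_*\theta_{n+1}=(\alpha_{n+1}\otimes\id)_*\theta_n$. For separable $B$, the maps
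\[ \Phi_n\colon E(P_{n+1},B)\longrightarrow K_1(B\otimes Z_n),\qquad f\longmapsto f_*\theta_n, \]
therefore form a morphism of inverse systems. Theorem~\ref{thm:riccati} provides an inverse up to a shift of the index.

\begin{proposition}\label{prop:intertwine}
There are homomorphisms $\Psi_n\colon K_1(B\otimes Z_{n+1})\to E(P_n,B)$, natural in the separable $C^*$-algebra $B$, such that
\begin{align*}
\Psi_n\circ\Phi_{n+1}&\colon E(P_{n+2},B)\longrightarrow E(P_n,B)\quad\text{and}\\
\Phi_n\circ\Psi_{n+1}&\colon K_1(B\otimes Z_{n+2})\longrightarrow K_1(B\otimes Z_n)
\end{align*}
are the connecting maps of the two inverse systems.
\end{proposition}

\begin{proof}
First let $B$ be unital and let $\zeta\in K_1(B\otimes Z_{n+1})$. We claim that there is a $^*$-homomorphism $\phi\colon P_{n+1}\to M_r(B)$, for some $r$, with
\begin{equation}\label{eq:phi}
\Phi_n([\phi])=(\id\otimes\gamma_n)_*\zeta .
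\end{equation}
Let $y$ be the $2/R_{n+1}$-solution of $c_{n+1}$ given by Theorem~\ref{thm:riccati}(i). Since $c^0=e_{00}$, the algebra $Z(c_{n+1},R_{n+1}/3)$ has a character sending $a_0$ to $1$ and the other generators to $0$. Applying it to $\Lambda_y$ shows that $1-y_0$ is invertible, so $y$ defines a $^*$-homomorphism $\phi$. As $\gamma_n$ factors through $Z(c_{n+1},R_{n+1}/3)$, equation \eqref{eq:phi} holds.

Suppose that $\phi'$ also satisfies \eqref{eq:phi}. By \eqref{eq:radii}, the families $(\phi(y_i))_{i\in I_n}$ and $(\phi'(y_i))_{i\in I_n}$ are $1/(2|J_n|R_n)$-solutions of $c_n$. Their pencils are invertible over $Z_n$ and have the same class. By Theorem~\ref{thm:riccati}(ii), after adding zero blocks they are joined by a path of $2/R_n$-solutions. Along this path $1-y_0$ is left invertible, and hence invertible. So the path is a homotopy between $(\phi\circ\alpha_n)\oplus0$ and $(\phi'\circ\alpha_n)\oplus0$. We may therefore define
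\[ \Psi_n(\zeta)=[\phi\circ\alpha_n]\in E(P_n,B). \]
Taking block sums shows that $\Psi_n$ is additive, and it is natural for unital $^*$-homomorphisms in $B$. Since the $\Phi_n$ commute with the connecting maps, \eqref{eq:phi} shows that $\Phi_n\circ\Psi_{n+1}$ is the connecting map.

For an arbitrary separable $B$, define $\Psi_n$ by restricting the map for $B^+$ to the kernels of the maps induced by $B^+\to\C$. By split exactness, this is a natural transformation of homology theories, and the statement about $\Phi_n\circ\Psi_{n+1}$ persists. As noted in Section~\ref{sec:prelim-E}, $\Psi_n$ is then natural for all morphisms in $E$-theory. By the Yoneda lemma, it is enough to compute $\Psi_n\circ\Phi_{n+1}$ on the identity of $B=P_{n+2}$. In that case $\zeta=\theta_{n+1}$, and \eqref{eq:phi} holds for $\phi=\alpha_{n+1}$, viewed as a map into $P_{n+2}^+$. So $\Psi_n(\theta_{n+1})=[\alpha_{n+1}\circ\alpha_n]$, as required.
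\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}]
The statement is invariant under $E$-equivalence in $A$, so we may assume that $A$ is non-zero and unital, and use the $Z_n$ and $\eta_n$ above. By Proposition~\ref{prop:intertwine}, the maps $\Phi_n$ induce isomorphisms on $\varprojlim$ and $\limone$. Combining this with \eqref{eq:milnor} and Proposition~\ref{prop:presentation} gives a natural exact sequence
\[ 0\longrightarrow\limone K_1(SB\otimes Z_n)\longrightarrow E(SA,B)\longrightarrow\varprojlim K_1(B\otimes Z_n)\longrightarrow0 . \]
By Lemma~\ref{lem:continuous}, each $\Phi_n$ induces a continuous map on $EL(P_{n+1},B)$. Each $\Psi_n$ is continuous because its domain is discrete. Hence Proposition~\ref{prop:intertwine} and Theorem~\ref{thm:CS}(ii) give isomorphisms of topological groups
\[ EL(SA,B)\cong\varprojlim EL(P_n,B)\cong\varprojlim K_1(B\otimes Z_n). \]
Now replace $B$ by $SB$, and use the homeomorphism $E(A,B)\cong E(SA,SB)$ and Bott periodicity. The image of $\theta_n$ in $K_1(SA\otimes Z_n)$ corresponds to $\eta_n$, so the resulting map on $E(A,B)$ is $f\mapsto(f_*\eta_n)_n$.
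\end{proof}

\subsection{Universality of the projections $p_n$}\label{sec:universal}

A second use of the Positivstellensatz shows that, up to homotopy, every projection in a tensor product with $A$ comes from some $p_n$.

\begin{proposition}\label{prop:universal}
Let $D$ be a unital $C^*$-algebra and let $p\in A\otimes D$ be a projection. For all sufficiently large $n$, there is a $^*$-homomorphism $\psi\colon Z_n\to D$ such that $\|(\id\otimes\psi)(p_n)-p\|<1$.
\end{proposition}

\begin{proof}
Choose $L=\sum_{i\in I_m}x_i\otimes d_i$, with the $d_i$ self-adjoint, so close to $3p-1$ that $L^2-L\geq1$ and $\|\chi_{[1,\infty)}(L)-p\|<1$. By Lemma~\ref{lem:generators}, the sums of hermitian squares in $\mathcal A\odot D$ form an archimedean quadratic module, and every unital $^*$-representation of $\mathcal A\odot D$ extends to $A\otimes D$. So $L^2-L$ is a sum of hermitian squares by Lemma~\ref{lem:psatz}. After increasing $m$ and setting the new $d_i$ equal to $0$, we get
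\[ L^2-L=\sum_{i,j\in I_m}x_ix_j\otimes H_{ij} \]
for a positive matrix $H\in M_{I_m}(D)$. The self-adjoint matrix
\[ (d_id_j)_{i,j\in I_m}-\sum_{k\in I_m}c^k\otimes d_k-H \]
is then in the kernel of $\mu\otimes\id_D$. It therefore equals $\sum_{k\in I'_m}c^k\otimes d_k$ for some self-adjoint $d_k\in D$. Put $d_k=0$ for $k\notin J_m$. If $n\geq m$ and $R_n^2\geq\|\sum_kd_k^2\|$, then $(d_k)_{k\in J_n}$ satisfies the relations of $Z_n$, with $(T_{ij})=H\oplus0$. The resulting $^*$-homomorphism $\psi$ satisfies $(\id\otimes\psi)(L_n)=L$.
\end{proof}

\section{Applications}\label{sec:applications}

We now deduce Theorems~\ref{thm:umct}, \ref{thm:kunneth}, and~\ref{thm:represent}, in this order. All $C^*$-algebras in this section are separable.

\subsection{The multicoefficient theorem}

Theorem~\ref{thm:umct} follows by combining the duality with Proposition~\ref{prop:universal}.

\begin{proof}[Proof of Theorem~\ref{thm:umct}]
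For the first statement, we may assume that $A$ is non-zero and unital. Consider the continuous homomorphisms
\[ EL(A,B)\longrightarrow\Hom\big(\bK(A),\bK(B)\big)\longrightarrow\varprojlim K_0(B\otimes Z_n), \]
where the second is $\tau\mapsto(\tau(\eta_n))_n$. Their composite is an isomorphism of topological groups by Theorem~\ref{thm:duality}. So it is enough to show that the second map is injective.

Suppose $\tau(\eta_n)=0$ for all $n$, and let $\kappa\in K_0(A\otimes D)$. For large $r$, the corner embedding $\iota\colon D\to M_r(D^+)$ takes $\kappa$ to a difference of classes of projections in $A\otimes M_r(D^+)$. By Proposition~\ref{prop:universal}, there are $n$ and $^*$-homomorphisms $\psi,\psi'\colon Z_n\to M_r(D^+)$ with
\[ (\id\otimes\iota)_*\kappa=(\id\otimes\psi)_*\eta_n-(\id\otimes\psi')_*\eta_n . \]
Naturality gives $(\id_B\otimes\iota)_*\tau(\kappa)=0$. The map $(\id_B\otimes\iota)_*$ is injective by stability and split exactness, so $\tau(\kappa)=0$.

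For the second statement, suppose $f\in E(A,B)$ induces an isomorphism on $K_0(\,\cdot\,\otimes D)$ for all $D$. Replacing $D$ by $SD$ gives the same for $K_1$. For any $C$, apply the five lemma to the exact sequences of Theorem~\ref{thm:duality} for $E(C,A)$ and $E(C,B)$. This shows that $f_*\colon E(C,A)\to E(C,B)$ is bijective for all $C$, so $f$ is invertible. The converse is clear.
\end{proof}

The Kirchberg--Phillips theorem \cite{Kirchberg, Phillips} states that every $KK$-equivalence between stable Kirchberg algebras is induced by an isomorphism. The same holds for unital Kirchberg algebras if the class of the unit is preserved. Together with Theorem~\ref{thm:umct}, this gives a classification by $K$-groups that does not assume the UCT.

\begin{corollary}\label{cor:kirchberg}
If $A$ and $B$ are stable Kirchberg algebras, then every isomorphism $\bK(A)\to\bK(B)$ is induced by an isomorphism $A\to B$. The same is true for unital Kirchberg algebras and isomorphisms taking $[1_A]\in K_0(A)$ to $[1_B]\in K_0(B)$.
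\end{corollary}

\subsection{The K\"unneth formula}

We recall two facts about commutative $C^*$-algebras. They satisfy the K\"unneth formula \cite{Schochet}. Also, for every $C^*$-algebra $A$, there are a commutative $C^*$-algebra $C$ and an element of $KK(C,A)=E(C,A)$ that induces an isomorphism on $K$-theory (see \cite{RS} or \cite[Section~23.10]{Blackadar}).

Let $\mathcal F$ be the family of universal $C^*$-algebras on finitely many contractions, subject to finitely many relations $\|w\|\leq t$, where $w$ is a $^*$-polynomial over $\mathbb Q[i]$ without constant term and $t\geq0$ is rational. This family is countable. Every $C^*$-algebra is the inductive limit of a sequence in $\mathcal F$, as one sees by choosing a generating sequence of contractions and enumerating the relations of this kind that it satisfies.

\begin{proof}[Proof of Theorem~\ref{thm:kunneth}]
For each $F\in\mathcal F$, choose a system $(Z_n^F)_n$ as in Theorem~\ref{thm:duality}, and put $Z=\bigoplus_{F,n}Z_n^F$. Choose a commutative $C$ and $g\in E(C,Z)$ inducing an isomorphism on $K$-theory, and let $U$ be a cone of $g$. Then $K_*(U)=0$.

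Let $A$ be any separable $C^*$-algebra. If $A$ is $E$-equivalent to a commutative $C^*$-algebra, then \eqref{eq:kunneth} holds for $A$ because it is invariant under $E$-equivalence. Clearly (ii) implies (iii).

Assume (iii). Choose a commutative $C'$ and $f\in E(C',A)$ inducing an isomorphism on $K$-theory, and let $N$ be a cone of $f$, so that $K_*(N)=0$. The K\"unneth formula for $C'$ gives $K_*(C'\otimes U)=0$. Together with (iii), this implies $K_*(N\otimes U)=0$. The K\"unneth formula for $C$ gives $K_*(N\otimes C)=0$. Hence $K_*(N\otimes Z)=0$, and so $K_*(N\otimes Z_n^F)=0$ for all $F$ and $n$. By Theorem~\ref{thm:duality},
\[ E(F,N)=E(F,SN)=0\qquad\text{for all }F\in\mathcal F . \]
Writing $N$ as an inductive limit of members of $\mathcal F$ and applying \eqref{eq:milnor}, we get $E(N,N)=0$. Thus $f$ is an $E$-equivalence. This proves the last sentence of the theorem.

Finally, an $E$-equivalence between nuclear $C^*$-algebras is a $KK$-equivalence. So a nuclear $C^*$-algebra is $E$-equivalent to a commutative one if and only if it satisfies the UCT \cite{RS}.
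\end{proof}

\begin{remark}
Any method that establishes the K\"unneth formula for a nuclear $C^*$-algebra now also establishes the UCT. This applies, for instance, to Willett's permanence theorem for approximate ideal structures \cite{Willett}. It is important here that the K\"unneth formula is required for all coefficient algebras $D$. We do not know whether the algebras $Z_n$ can be taken to be nuclear when $A$ is nuclear, or whether nuclear coefficients suffice in Theorem~\ref{thm:kunneth}(ii).
\end{remark}

\subsection{Continuous homology theories}

Let $H$ be a continuous homology theory. By the Yoneda lemma, natural transformations $E(C,\,\cdot\,)\to H$ correspond to elements of $H(C)$. Proposition~\ref{prop:intertwine} allows us to factor each of them through $K$-theory with coefficients.

\begin{lemma}\label{lem:factor}
Every natural transformation $E(C,\,\cdot\,)\to H$ factors as
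\[ E(C,\,\cdot\,)\longrightarrow\bK(D)\longrightarrow E(C',\,\cdot\,)\longrightarrow H \]
for some $C^*$-algebras $D$ and $C'$.
\end{lemma}

\begin{proof}
By Bott periodicity, we may assume that $C=SA$ with $A$ non-zero and unital. As $H$ is continuous, the given element of $H(SA)$ lifts to $H(P_n)$ for some $n$. So the transformation factors through the restriction map $E(SA,\,\cdot\,)\to E(P_n,\,\cdot\,)$. By Proposition~\ref{prop:intertwine}, this map factors through $K_1(\,\cdot\,\otimes Z_{n+1})\cong\bK(SZ_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:represent}]
Suppose that $H$ has countable values. We construct a sequence of natural transformations
\[ \bK(D_1)\longrightarrow E(C_1,\,\cdot\,)\longrightarrow\bK(D_2)\longrightarrow E(C_2,\,\cdot\,)\longrightarrow\cdots \]
with compatible maps to $H$, starting with $D_1=C_1=0$. Suppose it has been constructed up to $E(C_j,\,\cdot\,)$, and let $\xi_j\in H(C_j)$ correspond to the map to $H$. At the next step we can carry out either of the following tasks, for any $F\in\mathcal F$.

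The first task is to put a given $\xi\in H(F)$ in the image. For this, use the factorization $E(C_j,\,\cdot\,)\to E(C_j\oplus F,\,\cdot\,)\to H$ determined by $(\xi_j,\xi)$, and apply Lemma~\ref{lem:factor} to the second map.

The second task is to kill a given $\kappa\in K_0(D_i\otimes F)$, with $i\leq j$, whose image in $H(F)$ is zero. The image $g\in E(C_j,F)$ of $\kappa$ satisfies $g_*\xi_j=0$. Complete $g$ to an exact triangle in which it is preceded by $h\in E(C,C_j)$. By exactness, $\xi_j=h_*\xi'$ for some $\xi'\in H(C)$. This gives a factorization $E(C_j,\,\cdot\,)\to E(C,\,\cdot\,)\to H$ whose first map sends $g$ to $g\circ h=0$. Again, apply Lemma~\ref{lem:factor} to the second map.

The family $\mathcal F$ and the groups $H(F)$ and $K_0(D_i\otimes F)$ are countable, so we can arrange that every task is carried out at some step. Then $\varinjlim\bK(D_j)\to H$ is bijective on each member of $\mathcal F$. Both functors are continuous, so it is an isomorphism.

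By Theorem~\ref{thm:umct}, the maps $\bK(D_j)\to\bK(D_{j+1})$ are induced by elements $f_j\in E(D_j,D_{j+1})$. These define an endomorphism $f$ of $\bigoplus_jD_j$ in $E$-theory. Let $D$ be a cone of $1-f$. For each $B$, the map induced by $1-f$ on $\bigoplus_jK_*(D_j\otimes B)$ is injective, with cokernel $\varinjlim K_*(D_j\otimes B)$. Hence $\bK(D)\cong\varinjlim\bK(D_j)\cong H$.

Conversely, each $\bK(D)$ is a continuous homology theory with countable values. The uniqueness of $D$ and the equivalence of categories now follow from Theorem~\ref{thm:umct}.
\end{proof}

\end{document}
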